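\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title[Universal Dynamics in the Three-Body Problem]{Universal Dynamics in the Planar Three-Body Problem with Fixed Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for any three positive masses that are not all equal, any negative energy and any sufficiently large angular momentum, a single Poincar\'e map of the planar Newtonian three-body problem is universal. Its iterates, restricted to locally invariant discs, approximate every area-preserving map of the disc with any number of derivatives.
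\end{abstract}

\maketitle

\section{Introduction}

We study how rich the dynamics of one three-body system can be. Let $m_0,m_1,m_2>0$ and consider the equations
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\neq i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_0,q_1,q_2\in\R^2.
\end{equation}
Put the center of mass at the origin, fix the energy $H_0<0$ and the angular momentum $\Theta$, and identify states that differ by a rotation. This gives a flow in dimension five. Let $r$ be the distance from $q_2$ to the center of mass of $q_0$ and $q_1$. For a large number $r_0$, the hypersurface
\[
\Sigma=\{\dot r=0,\ \ddot r<0,\ r>r_0\}
\]
is transverse to the flow. Its first return map $P$ is a partially defined symplectic map in dimension four.

Write $\D_a$ for the closed disc of radius $a$ about the origin of $\R^2=\C$, and $\D=\D_1$. Area-preserving will mean having Jacobian $1$. We call $P$ \emph{universal} (in dimension two) if the following holds. For every smooth area-preserving embedding $F:\D\to\R^2$, every $k\geq1$ and every $\e>0$, there are a closed disc $B\supset\D\cup F(\D)$, a $C^k$ embedding $\iota:B\to\Sigma$ with symplectic image, and an integer $p\geq1$ such that
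\begin{equation}\label{universal}
P^p(\iota(\D))\subset\iota(B),\qquad \|\iota^{-1}\circ P^p\circ\iota-F\|_{C^k(\D)}<\e.
\end{equation}

The notion of universal dynamics is due to Bonatti and D\'iaz \cite{BD} and Turaev \cite{Tu}; see \cite{MT} for a recent account that includes invariant discs of lower dimension. Universal area-preserving maps are locally generic \cite{GTS,GT}, and Berger, Florio and Peralta-Salas found them among steady Euler flows \cite{BFP}. These results rest on perturbing the system within an infinite-dimensional class. In \eqref{newton} no such freedom exists.

Chaotic motions in the three-body problem go back to Sitnikov, Alekseev and Moser; see \cite{Mo}. Guardia, Mart\'in, Paradela and Seara \cite{GMPS} constructed hyperbolic sets for \eqref{newton} whenever the masses are not all equal. For the same masses, Guardia and Paradela \cite{GP} constructed symplectic blenders, through a theorem on the local transitivity of a pair of twist maps. Newhouse domains for restricted problems were obtained in \cite{GMP}. The question whether universal maps occur in celestial mechanics was taken up by Garrido and Mart\'in \cite{GM}, who gave a partial answer. They approximate any given $F$ by a renormalized Poincar\'e map of a restricted circular $(n+1)$-body problem, in which the number of bodies and their masses are chosen to suit $F$ and the accuracy. We answer the question affirmatively for three bodies, with all parameters fixed before $F$ is given.

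\subsection{Problem setup and strategy}\label{sec:setup}
Let $Q_1=q_1-q_0$, and let $Q_2$ be the vector from the center of mass of $q_0,q_1$ to $q_2$, so that $r=|Q_2|$. In suitable units the Hamiltonian is
\begin{equation}\label{ham}
H=-\frac{\nu}{2L^2}+E+R(Q_1,Q_2),\qquad E=\frac{|\dot Q_2|^2}{2}-\frac1{|Q_2|}.
\end{equation}
The first term is the Kepler energy of $Q_1$, where $L$ is its Delaunay action and $\nu>0$ is a constant. The function $R$ is homogeneous of degree $-1$ and vanishes to second order at $Q_1=0$.

We measure angles from the pericenter of the osculating conic of $Q_2$. Let $\lambda$, $\gamma$ and $\Gamma$ be the mean longitude, the longitude of the pericenter and the angular momentum of the inner ellipse. We use the Poincar\'e variable
\[
z=\sqrt{2(L-\Gamma)}\,e^{i\gamma}\in\mathcal D:=\{|z|^2<L_0\},\qquad\hbox{where }-\frac\nu{2L_0^2}=H_0.
\]

Let $W^\pm$ be the union of the orbits along which, as $t\to\pm\infty$, $Q_1$ stays bounded, $r\to\infty$, $\dot r\to0$, and $z$ tends to a limit $z^\pm\in\mathcal D$. These are the stable and unstable manifolds of parabolic infinity, and they are immersed hypersurfaces. A \emph{homoclinic channel} is a smooth family of orbits in $W^-\cap W^+$, parametrized by $z^-$ in a closed disc, along which $W^-$ and $W^+$ are transverse. Its \emph{scattering map} \cite{DLS} is $S:z^-\mapsto z^+$.

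For large $\Theta$, two channels are constructed in \cite{GMPS}. Their scattering maps are twist maps around two different but very close points. We show that every composition of them is approximated by an iterate of $P$ on a locally invariant disc. The problem is then to show that two fixed twist maps $g,h$ generate everything.

If the distance between their centers could be sent to zero, the choice between $g$ and $h$ at each step would act as a control in the equation $\dot w=i|w|^2w+u(t)$. The nonlinear interactions in this equation generate all Hamiltonians. For a fixed system, however, the distance is a fixed number. The main step is to manufacture the missing small parameter. We replace $(g,h)$ by
\begin{equation}\label{words}
\hat g=g^{a-2}\circ g\circ h,\qquad \hat h=g^{a-2}\circ h\circ g
\end{equation}
for a suitable integer $a$, and rescale. The new pair has the same form as the old one. Its centers are closer together but still different, so the step can be repeated forever. No inverse of $g$ or $h$ is used, which matters because orbits only run forward in time.

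The use of iterated commutators to approach the identity is classical; see \cite{Gh} for groups of diffeomorphisms. The same idea underlies the Solovay--Kitaev theorem, of which a version without inverses is proved in \cite{BG}.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $m_0,m_1,m_2>0$ with $m_0\neq m_1$, and let $H_0<0$. There is $\Theta_0$ such that for every $\Theta$ with $|\Theta|\geq\Theta_0$ and every sufficiently large $r_0$, the map $P$ is universal.
\end{theorem}

After relabeling the bodies, this covers all masses that are not all equal.

Theorem~\ref{thm:main} is deduced from a statement about maps of the plane. A \emph{chart} is a smooth diffeomorphism of $\R^2$ with constant Jacobian. A \emph{word} in $g,h$ is a finite composition of these two maps, without inverses. It is defined at a point if each letter is applied within its own domain. We call $(g,h)$ a \emph{universal pair} if for every compactly supported Hamiltonian diffeomorphism $F$ of $\R^2$, every closed disc $B$, every $k$ and every $\e>0$, there are a chart $\phi$ and a word $\mathsf w$, defined on $\phi(B)$, with
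\[
\|\phi^{-1}\circ\mathsf w\circ\phi-F\|_{C^k(B)}<\e.
\]
If two words in $g,h$, written in a common chart, form a universal pair, then so do $g$ and $h$.

\begin{theorem}\label{thm:pair}
For every sufficiently small $\kappa>0$, the twist map
\[
\mathcal T(z)=z\,e^{i\kappa(2+|z|^2)}
\]
has a neighborhood in $C^4(\D_2)$ with the following property. Any two smooth area-preserving maps in this neighborhood that have no common fixed point form a universal pair.
\end{theorem}

\begin{remark}
By structural stability, every compact hyperbolic set of an area-preserving map $F$ in the interior of $\D$ is topologically conjugate to an invariant set of an iterate of $P$. All of these sets occur on the same level of energy and angular momentum.
\end{remark}

\begin{remark}
We do not treat three equal masses, and we make no claim about approximating symplectic maps in dimension four. Apart from textbook facts, the proof quotes one result, Proposition~\ref{prop:GMPS}, which is taken from \cite{GMPS}. Theorem~\ref{thm:pair} does not depend on it.
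\end{remark}

Section~\ref{sec:ren} develops the renormalization \eqref{words} and proves Theorem~\ref{thm:pair}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The long excursions of the third body are analyzed in Appendix~\ref{app:passage}, and Appendix~\ref{app:graph} contains a lemma on invariant graphs.

\section{The renormalization of a pair of twist maps}\label{sec:ren}

In this section $C,c,C_0,C_1$ are absolute constants, and $C_\kappa$ may depend on $\kappa$. A pair of smooth area-preserving maps $g,h:\D\to\C$ is \emph{normalized} if, for some real $\omega$,
\begin{equation}\label{normalized}
\begin{gathered}
g(z)=e^{i\omega}z(1+i\kappa|z|^2)+O(|z|^4),\\
|D^4g|,\ |D^4h|\leq\kappa\ \hbox{ on }\D,\qquad h(0)\neq0.
\end{gathered}
\end{equation}
To such a pair we attach the numbers
\begin{gather*}
d=|h(0)|,\qquad \eta=\|h-g\|_{C^3(\D)},\qquad \delta=\dist(|\omega|,[\kappa,3\kappa]),\\
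M_k=\max_{\D}\max(|D^kg|,|D^kh|).
\end{gather*}
Note that $0<d\leq\eta$.

We use the Birkhoff normal form as follows. Let $\kappa/2\leq|\omega|\leq4\kappa$ and $0\leq b\leq14$. For small $\kappa$, the number $e^{i\omega}$ is not a root of unity of order at most four. Suppose that an area-preserving map $f$ has a fixed point $p$ with $|p|\leq t$. Suppose also that the $3$-jet of $f(p+\cdot)-p$ is within $t$ of $e^{i\omega}z(1+ib|z|^2)$, where $t$ is small in terms of $\kappa$. Then there is an area-preserving chart $\beta$ with $\beta(0)=p$ such that
\begin{equation}\label{birkhoff}
\begin{gathered}
\beta^{-1}\circ f\circ\beta(z)=e^{i\tilde\omega}z(1+i\tilde b|z|^2)+O(|z|^4),\\
|\tilde\omega-\omega|+|\tilde b-b|\leq C_\kappa t,\qquad \|\beta-\id\|_{C^k}\leq C_{k,\kappa}\,t\quad\hbox{for all }k.
\end{gathered}
\end{equation}
Indeed, $\beta$ is a composition of time-one maps of cut-off polynomial Hamiltonians of degrees one to four. Their coefficients depend smoothly on $p$ and on the jet, and they vanish when $t=0$.

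\subsection{One renormalization step}

\begin{proposition}\label{prop:step}
There is $C_0\geq1$ such that for every small $\kappa$ there is $\eta_*>0$ with the following property. Let $(g,h)$ be normalized, with $\eta\leq\eta_*$ and $\delta\leq\kappa/2$. Then two words in $g,h$, written in a common chart, form a normalized pair $(\tilde g,\tilde h)$ with
\begin{equation}\label{step1}
\tilde\eta\leq C_0\sqrt\kappa\,\eta,\qquad \tilde d\geq C_0^{-1}\sqrt\kappa\,d,\qquad \tilde\delta\leq\delta+C_\kappa\eta.
\end{equation}
Moreover, for each $k\geq5$,
\begin{equation}\label{step2}
\tilde M_k\leq\tfrac12M_k+A_k,
\end{equation}
where $A_k$ depends only on $k$, $\kappa$ and upper bounds for $M_4,\dots,M_{k-1}$.
\end{proposition}

\begin{proof}
Throughout, $\eta_*\leq\kappa^2$ is taken small in terms of $\kappa$.

\medskip
\noindent\textbf{Step 1: The two words.}
The numbers $a|\omega|-2\pi$, $a\in\Z$, form a progression with step $|\omega|$. Of two consecutive terms enclosing $0$, one has modulus in $[|\omega|/2,|\omega|]$. The other has modulus at most $|\omega|/2$, and the term beyond it has modulus in $[|\omega|,3|\omega|/2]$. Take a term of the first kind if $|\omega|\geq2\kappa$, and of the last kind otherwise. This gives an integer $a$ with $1\leq a\kappa\leq14$, and a number $\omega'\equiv a\omega\pmod{2\pi}$ with
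\[
\dist(|\omega'|,[\kappa,3\kappa])\leq\delta.
\]
Define $\hat g,\hat h$ by \eqref{words}.

By \eqref{normalized} and Taylor's formula, $g$ and $h$ are within $C\kappa$ of the identity in $C^4(\D)$. Since $a\kappa\leq14$, the discrete Gronwall inequality shows that every word of length at most $a$ is defined on a disc $\D_c$. There it has $C^4$ norm at most $C$ and is $C$-bi-Lipschitz. Hence $\hat g$ is within $C\eta$, in $C^3(\D_c)$, of
\[
g^a(z)=e^{i\omega'}z(1+ia\kappa|z|^2)+O(|z|^4).
\]

\noindent\textbf{Step 2: The chart.}
We have $|\hat g(0)|\leq Cd$ and $|1-e^{i\omega'}|\geq\kappa/3$. So $\hat g$ has a fixed point $p$ with
\begin{equation}\label{fixed}
|p|\leq Cd/\kappa.
\end{equation}
Apply \eqref{birkhoff} to $f=\hat g$, with $\omega'$ in place of $\omega$, $b=a\kappa$ and $t=C\eta/\kappa$. We may assume that $\|\beta-\id\|_{C^4}\leq\kappa$. Put
\[
\sigma=(\kappa/\tilde b)^{1/2},\quad \phi(z)=\beta(\sigma z),\quad \tilde g=\phi^{-1}\circ\hat g\circ\phi,\quad \tilde h=\phi^{-1}\circ\hat h\circ\phi.
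\]
Then $c\sqrt\kappa\leq\sigma\leq C\sqrt\kappa$, so both maps are defined on $\D$. The $3$-jet of $\tilde g$ has the form required in \eqref{normalized}, and the bound on $\tilde\delta$ holds. Rescaling multiplies derivatives of order $j$ by $\sigma^{j-1}$. Therefore $\tilde M_4\leq C\kappa^{3/2}\leq\kappa$.

\medskip
\noindent\textbf{Step 3: The difference of the two words.}
Write $\Delta=h-g$ and $g_0=g-\id$. Then
\[
h\circ g-g\circ h=(\Delta\circ g-\Delta)-(g_0\circ h-g_0\circ g).
\]
Since $\|g_0\|_{C^4}\leq C\kappa$, on $\D_c$ we get
\begin{equation}\label{comm}
\|h\circ g-g\circ h\|_{C^1}\leq C\kappa\eta,\qquad \|h\circ g-g\circ h\|_{C^3}\leq C\eta.
\end{equation}
These bounds persist after composing with $g^{a-2}$ and conjugating by $\beta$. After rescaling,
\[
\tilde\eta\leq C(\kappa\sigma^{-1}+\kappa+\sigma+\sigma^2)\eta\leq C\sqrt\kappa\,\eta.
\]

For the lower bound, $g(0)=0$ gives
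\[
|h(g(0))-g(h(0))|=|h(0)-g(h(0))|\geq\kappa d/4.
\]
By \eqref{fixed} and \eqref{comm}, moving the argument from $0$ to $p$ changes this quantity by at most $Cd\eta\leq\kappa d/8$. Since $g^{a-2}$ and $\beta$ are $C$-bi-Lipschitz,
\[
\tilde d=\sigma^{-1}\big|\beta^{-1}(\hat h(p))-\beta^{-1}(\hat g(p))\big|\geq c\sqrt\kappa\,d>0.
\]
Thus $(\tilde g,\tilde h)$ is normalized and \eqref{step1} holds.

\medskip
\noindent\textbf{Step 4: Higher derivatives.}
Expand $D^k(\beta^{-1}\circ\hat g\circ\beta)$ by the chain rule. There are $a$ terms containing a derivative of order $k$ of one of the letters. Each is bounded by $C_1^{k+1}M_k$, because the first derivatives of all partial compositions are bounded by an absolute constant $C_1$. The other terms are bounded in terms of $k$, $\kappa$ and $M_4,\dots,M_{k-1}$. The same holds for $\hat h$. After rescaling, the coefficient of $M_k$ is
\[
aC_1^{k+1}\sigma^{k-1}\leq C\kappa^{-1}(C\sqrt\kappa)^{k-1}.
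\]
For small $\kappa$ this is at most $1/2$ for all $k\geq5$ at once, which proves \eqref{step2}.
\end{proof}

\subsection{Induction steps}
From now on $\kappa$ is fixed, and is so small that also
\[
C_0\sqrt\kappa\leq\min\big(\tfrac12,\ (C_0^{-1}\sqrt\kappa)^{3/4}\big).
\]

\begin{proposition}\label{prop:sequence}
Let $g,h$ be smooth area-preserving maps without a common fixed point, sufficiently close to $\mathcal T$ in $C^4(\D_2)$. Then there are normalized pairs $(g_n,h_n)$, each consisting of two words in $g,h$ written in a common chart, such that
\begin{equation}\label{sequence}
\kappa/2\leq|\omega_n|\leq4\kappa,\qquad 0<d_n\to0,\qquad \eta_n=O(d_n^{3/4}).
\end{equation}
Moreover, $g_n$ and $h_n$ are bounded in $C^k(\D)$ for every $k$.
\end{proposition}

\begin{proof}
The origin is a nondegenerate fixed point of $\mathcal T$, and $D^4\mathcal T=O(\kappa^2)$. Apply \eqref{birkhoff} at the nearby fixed point of $g$, and rescale by a factor close to $1$. Since $h$ moves this point, we obtain a normalized pair $(g_1,h_1)$. It has $\delta_1=0$, and $\eta_1$ is as small as we wish.

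Now apply Proposition~\ref{prop:step} repeatedly. At each step $\eta_n$ is at least halved, so $\delta_n\leq2C_\kappa\eta_1\leq\kappa/2$ and the hypotheses persist. By \eqref{step1} and the choice of $\kappa$, the ratio $\eta_n/d_n^{3/4}$ does not increase. Also $0<d_n\leq\eta_n\to0$. The bounds in $C^k$ follow from \eqref{step2} by induction on $k$.
\end{proof}

\subsection{The limit equation}
Long words in $g_n,h_n$ will converge to flow maps of
\begin{equation}\label{control}
\dot w=i|w|^2w+u(t),\qquad w\in\C,
\end{equation}
where $u$ is a piecewise constant complex function. These maps are globally defined, since $|w|$ grows at most linearly. The next lemma is the classical counterpart of an observation of Lloyd and Braunstein \cite{LB}. Its proof is the saturation method of control theory \cite{Ju}; see \cite{BT,KPS} for closely related statements.

\begin{lemma}\label{lem:control}
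Every compactly supported Hamiltonian diffeomorphism of $\C$ is a limit of flow maps of \eqref{control}, with all derivatives and uniformly on compact sets.
\end{lemma}

\begin{proof}
Call a smooth map on an open set \emph{attainable} if it is such a limit on that set. Compositions and limits of attainable maps are attainable. Let $\mathcal C$ be the set of smooth real functions $f$ such that, for every $t>0$, the time-$t$ map of $\dot w=i\nabla f$ is attainable on its domain. By continuous dependence and the Trotter product formula, $\mathcal C$ is a closed convex cone in $C^\infty(\C)$. By the product formula for commutators, the vector space $\mathcal E=\mathcal C\cap(-\mathcal C)$ is closed under Poisson brackets.

Taking $u=0$ gives $|w|^4\in\mathcal C$. Large controls over short times give all translations. Hence $\mathcal E$ contains the affine functions, and $\mathcal C$ is invariant under translations. For a unit vector $v$ and $t\to\infty$,
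\[
\frac{|w+tv|^4+|w-tv|^4-2t^4}{4t^2}\longrightarrow|w|^2+2(w\cdot v)^2,
\]
where the dot is the real scalar product. The limit is a positive definite quadratic form, so its flow is periodic and it belongs to $\mathcal E$. These forms span all quadratic forms.

Subtracting the terms of degree at most two from $|w+tv|^4$ now gives $|w|^4+4t|w|^2(w\cdot v)\in\mathcal C$. Dividing by $|t|$ and letting $t\to\pm\infty$, we obtain $|w|^2(w\cdot v)\in\mathcal E$.

The homogeneous polynomials of a given degree form an irreducible module under brackets with quadratic forms. So $\mathcal E$ contains all cubics. With $w=x+iy$ we have $\{x^j,xy^2\}=\pm2jx^jy$, so by induction $\mathcal E$ contains all polynomials. Being closed, it contains all smooth functions. Finally, a Hamiltonian diffeomorphism is a limit of compositions of autonomous Hamiltonian flows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
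By Lemma~\ref{lem:control}, it suffices to approximate the flow map $\Phi$ of \eqref{control} over an interval $[0,t_*]$, for a fixed control $u$. We use the pairs of Proposition~\ref{prop:sequence}. All limits are as $n\to\infty$, and errors are measured in $C^k$ on compact sets.

Fix a large integer $Q$ and a large constant $A$, and let $K_0=\lceil Ad_n^{-2/3}\rceil$. By Dirichlet's theorem there is $K\in\{K_0,2K_0,\dots,QK_0\}$ with
\begin{equation}\label{dirichlet}
|e^{iK\omega_n}-1|\leq2\pi/Q.
\end{equation}
Put
\[
\tau=t_*/K,\qquad \rho=(\tau/\kappa)^{1/2},\qquad \Lambda=\frac{d_n}{\rho\tau}.
\]
Then $\rho$ is comparable to $d_n^{1/3}$, and $\Lambda$ is bounded. Since $\Lambda\geq\sqrt\kappa(A/t_*)^{3/2}$, we can choose $A$ so that $\Lambda\geq4\sup|u|$.

By \eqref{sequence}, $\eta_n=O(\rho^{9/4})=o(\tau)$. Together with the uniform bounds on all derivatives, this gives
\begin{align*}
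\rho^{-1}g_n(\rho z)&=e^{i\omega_n}(z+i\tau|z|^2z)+o(\tau),\\
\rho^{-1}h_n(\rho z)&=e^{i\omega_n}(z+i\tau|z|^2z)+\tau\Lambda\,h_n(0)/d_n+o(\tau).
\end{align*}
Consider a word of length $K$. For $0\leq l<K$, let $\theta_l=0$ if step $l$ uses $g_n$, and $\theta_l=1$ if it uses $h_n$. Write the point reached after $l$ steps as $\rho e^{il\omega_n}w_l$. Then
\begin{equation}\label{euler}
w_{l+1}=w_l+\tau\big(i|w_l|^2w_l+\Lambda\theta_le_l\big)+o(\tau),\qquad e_l=e^{-i(l+1)\omega_n}\frac{h_n(0)}{d_n}.
\end{equation}

To choose the letters, set
\[
\pi_l=\frac12+\frac2\Lambda\operatorname{Re}\big(u(l\tau)\bar e_l\big)\in[0,1],
\]
so that
\[
\Lambda\pi_le_l=u(l\tau)+\tfrac12\Lambda e_l+\overline{u(l\tau)}\,e_l^2.
\]
Sums of $e_l$ and of $e_l^2$ over intervals of integers are bounded, by \eqref{sequence}. Choose $\theta_l\in\{0,1\}$ successively so that $(\theta_l-\pi_l)e_l$ has nonpositive scalar product with $\sum_{j<l}(\theta_j-\pi_j)e_j$. The latter sum then has modulus at most $\sqrt l$. Consequently
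\[
y_l:=\tau\sum_{j<l}\big(\Lambda\theta_je_j-u(j\tau)\big)=O(\sqrt\tau),\qquad 0\leq l\leq K.
\]

In the variable $w_l-y_l$, the recursion \eqref{euler} is Euler's scheme for \eqref{control}, with an error $o(\tau)$ at each step. Hence the word is defined for $w_0$ in any given compact set once $n$ is large, and the map $w_0\mapsto w_K$ converges to $\Phi$ in $C^k$. In the chart $z\mapsto\rho z$, the word equals $e^{iK\omega_n}\Phi+o(1)$. Since $Q$ in \eqref{dirichlet} is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{A key lemma}
We first transfer universality from the scattering maps to $P$. In this subsection the masses, $H_0$ and $\Theta$ are fixed, with $\Theta>2L_0$.

Let $s$ be the time since pericenter on the osculating conic of $Q_2$. For $E<0$ its period is $T(E)=2\pi(-2E)^{-3/2}$. The angular momentum of $Q_2$ is $G=\Theta-L+|z|^2/2$. The pairs $(s,E)$ and $(\lambda,L)$, together with the two real components of $z$, are canonical coordinates for the reduced problem. When $r$ is large, the equation $H=H_0$ determines $L$. So $(E,\lambda,z)$ are coordinates on the sections $\Sigma^\pm=\{s=\pm s_0\}$, where $s_0$ is a large constant, and on $\Sigma$, where $s=\pm T(E)/2$.

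If $R$ is neglected, the frequency of $\lambda$ is
\[
\varpi(E)=\nu^{-1/2}\big(2(E-H_0)\big)^{3/2}.
\]
For a large integer $n$ and $(u,v,z)\in\R^2\times\mathcal D$, let $\chi_n(u,v,z)$ be the point of $\Sigma$ with the given $z$ and with
\begin{equation}\label{chart}
E=\frac{H_0}{1+\nu^{1/3}\big(n+\frac{v-u}{2\pi}\big)^{2/3}},\qquad \lambda=\pi n+\frac{u+v}2.
\end{equation}
This choice makes $\varpi T=2\pi n+v-u$, so that
\begin{equation}\label{phases}
\lambda=u+\varpi T/2\equiv v-\varpi T/2\pmod{2\pi}.
\end{equation}
Thus $u$ and $v$ represent the phases of the inner pair at the beginning and at the end of the excursion. The following is proved in Appendix~\ref{app:passage}, with $\T=\R/2\pi\Z$.

\begin{proposition}\label{prop:passage}
For large $s_0$ there are analytic embeddings $\Omega^\pm:\T\times\mathcal D\to\Sigma^\pm$ such that the orbits through $\Omega^\pm(\T\times\{z\})$ are exactly the orbits of $W^\pm$ with $z^\pm=z$.

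Let $(u,v,z)$ range over a compact set and let $n$ be large. Then the orbit of $\chi_n(u,v,z)$ comes from a point $\Omega_n^+(u,v,z)\in\Sigma^+$, goes on to a point $\Omega_n^-(u,v,z)\in\Sigma^-$, and meets $\Sigma$ only once in between. As $n\to\infty$,
\[
\Omega_n^+(u,v,z)\to\Omega^+(u,z),\qquad \Omega_n^-(u,v,z)\to\Omega^-(v,z),\qquad L\circ\chi_n\to L_0,
\]
uniformly with all derivatives.
\end{proposition}

\begin{lemma}\label{lem:key}
If the scattering maps $S_1,S_2$ of two homoclinic channels form a universal pair, then $P$ is universal for every sufficiently large $r_0$.
\end{lemma}

\begin{proof}
Each orbit of a channel passes through $\Sigma^-$ at a point of the image of $\Omega^-$, and later through $\Sigma^+$ at a point of the image of $\Omega^+$. Take $r_0$ larger than the maximum of $r$ on the compact set formed by the arcs between these points. Let $\mathcal G_j$ be the transition map from $\Sigma^-$ to $\Sigma^+$ defined by the flow near the arcs of the $j$-th channel. There are smooth real functions $a_j,b_j$ with
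\[
\mathcal G_j\big(\Omega^-(a_j(z),z)\big)=\Omega^+\big(b_j(z),S_j(z)\big).
\]

The channel is parametrized by $z^-$, while $z^-$ is constant along the curve $v\mapsto\Omega^-(v,z)$. So this curve, which lies in $W^-$, is not tangent to $W^-\cap W^+$. By transversality it is not tangent to $W^+$. It follows that the system of four equations
\begin{equation}\label{nondeg}
\mathcal G_j(\Omega^-(v,z))=\Omega^+(u',z')
\end{equation}
has an invertible Jacobian with respect to $(v,u',z')$ along the channel.

\medskip
\noindent\textbf{Step 1: The choice of a word.}
Let $F$, $k$, $\e$ be as in \eqref{universal}. The maps $(F(tz)-F(0))/t$ and a path of affine maps join $F$ to the inclusion through area-preserving embeddings. Extending the Hamiltonian of this path, we extend $F$ to a compactly supported Hamiltonian diffeomorphism.

Let $B$ be a closed disc about the origin with $\D\cup F(\D)$ in its interior. Let $\psi$ be a cut-off function equal to $1$ on $B$ and supported in the interior of $2B$. By hypothesis, there are a chart $\phi$ and a word $\mathsf w=S_{j_p}\circ\dots\circ S_{j_1}$ such that $S:=\phi^{-1}\circ\mathsf w\circ\phi$ is as close to $F$ in $C^k(2B)$ as we wish. Then
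\[
\hat S=F+\psi\,(S-F)
\]
is a compactly supported diffeomorphism of the plane, $\|\hat S-F\|_{C^k}<\e/2$, and $\hat S(\D)$ lies in the interior of $B$. The word and the chart are now fixed.

\medskip
\noindent\textbf{Step 2: Orbits that follow the word.}
For large $n$, consider the equations
\begin{equation}\label{chain}
\mathcal G_{j_l}\big(\Omega_n^-(u_{l-1},v_{l-1},z_{l-1})\big)=\Omega_n^+(u_l,v_l,z_l),\qquad l=1,\dots,p.
\end{equation}
They say that $P$ sends $\chi_n(u_{l-1},v_{l-1},z_{l-1})$ to $\chi_n(u_l,v_l,z_l)$. We regard $u_0,v_p,z_0$ as data, and the triples $(v_{l-1},u_l,z_l)$ as unknowns.

In the limit $n\to\infty$, each equation becomes \eqref{nondeg}. The limit system has the solution
\[
v_{l-1}=a_{j_l}(z_{l-1}),\qquad u_l=b_{j_l}(z_{l-1}),\qquad z_l=S_{j_l}(z_{l-1}),
\]
which does not depend on $u_0$ or $v_p$. Its Jacobian there is block triangular with invertible diagonal blocks. By Proposition~\ref{prop:passage} and the implicit function theorem, \eqref{chain} has a solution that converges to this one with all derivatives, for $z_0\in\phi(2B)$ and $(u_0,v_p)$ in any fixed compact set.

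Thus there are smooth functions $a,b$ on $2B$, and functions $f_i=f_i(u,v',\zeta)$ that tend to zero with all derivatives as $n\to\infty$, with the following property. If
\begin{equation}\label{cross}
v=a(\zeta)+f_1,\qquad u'=b(\zeta)+f_2,\qquad \zeta'=S(\zeta)+f_3,
\end{equation}
then $P^p\big(\chi_n(u,v,\phi(\zeta))\big)=\chi_n(u',v',\phi(\zeta'))$.

\medskip
\noindent\textbf{Step 3: The disc.}
Apply Lemma~\ref{lem:graph} of Appendix~\ref{app:graph} to $\hat S$, $\psi a$, $\psi b$ and $\psi f_i$. It gives functions $U,V$, bounded in $C^k$ independently of $n$, and a map $\Psi$ that tends to $\hat S$ in $C^k$. Set
\[
\iota(\zeta)=\chi_n\big(U(\zeta),V(\zeta),\phi(\zeta)\big),\qquad\zeta\in B.
\]
This is a $C^k$ embedding, because its $z$ component is $\phi$.

For large $n$ we have $\Psi(\D)\subset B$. For $\zeta\in\D$, the relations \eqref{graph} are \eqref{cross} with $\zeta'=\Psi(\zeta)$. So $P^p\circ\iota=\iota\circ\Psi$ on $\D$, and \eqref{universal} follows.

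Finally, $dE\wedge ds=0$ on $\Sigma$, and $\iota^*(dL\wedge d\lambda)\to0$ by Proposition~\ref{prop:passage}. The pullback of the symplectic form therefore tends to a nonzero constant multiple of the area form. So $\iota(B)$ is symplectic for large $n$.
\end{proof}

\subsection{Universality result}
We need the following consequence of the asymptotic formulas for the scattering maps in \cite[Section 4]{GMPS}. In that paper angles are measured from $Q_2$. The direction of $Q_2$ tends to the opposite of the pericenter direction on $W^\pm$, so the limit variables used there differ from our $z^\pm$ only by a fixed similarity of the plane. By scaling, the value of $H_0<0$ plays no role. Let $J$ denote the rotation by $\pi/2$.

\begin{proposition}[Guardia, Mart\'in, Paradela, Seara]\label{prop:GMPS}
Let $m_0\neq m_1$ and $H_0<0$. There are constants $c_1,c_2\neq0$ and $N>0$ such that, for all large $\Theta$, there are two homoclinic channels with area-preserving scattering maps $S_1,S_2$. These maps have fixed points $p_1,p_2$ with the following properties as $\Theta\to\infty$.
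\begin{enumerate}
\item $p_1\neq p_2$, both points tend to $0$, and $|p_1-p_2|$ is exponentially small in $\Theta$.
\item $S_j$ is defined on the disc of radius $\Theta^{-N}$ about $p_j$, and its $C^4$ norm there is at most $\Theta^N$.
\item $DS_j(p_j)=I+\Theta^{-3}(c_1J+o(1))$, and the first Birkhoff coefficient of $S_j$ at $p_j$ is $\tau_j=\Theta^{-3}(c_2+o(1))$.
\end{enumerate}
\end{proposition}

The maps $S_j$ are smooth, by \eqref{nondeg} and the implicit function theorem. To leading order both are the time-one map of the averaged quadrupole interaction. This is a multiple of $\Theta^{-3}(1+\frac32e^2)$, where $e$ is the inner eccentricity, and it accounts for (3). The difficult part of the proposition is the transversality and the inequality $p_1\neq p_2$, which are exponentially small effects.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a reflection of the plane of motion we may assume that $\Theta>0$. After passing to the chart $z\mapsto\bar z$, if necessary, we may assume that $c_2>0$. By (3), the eigenvalues of $DS_j(p_j)$ are $e^{\pm i\omega_j}$, with $\omega_j=\Theta^{-3}(c_1+o(1))$, and its eigenvectors converge to those of $J$.

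The divisors in the Birkhoff normalization of $S_j$ up to order three are bounded below by a multiple of $\Theta^{-3}$. Hence there is a polynomial map $\beta_j$ of degree three, with coefficients bounded by a power of $\Theta$, such that $\beta_j(0)=p_j$, $D\beta_j(0)=I+o(1)$, and
\[
\beta_j^{-1}\circ S_j\circ\beta_j(z)=z\,e^{i(\omega_j+\tau_j|z|^2)}+O(|z|^4).
\]
By (2), there is $N_1$ such that these coefficients, and the fourth derivatives of the remainder on the disc of radius $\Theta^{-N_1}$, are at most $\Theta^{N_1}$. Put $\rho=\Theta^{-N_1-4}$. In $C^4(\D_4)$ we have
\begin{equation}\label{rescaled}
\rho^{-1}\beta_j^{-1}\circ S_j\circ\beta_j(\rho z)=z\,e^{i(\omega_j+\tau_j\rho^2|z|^2)}+O(\Theta^{N_1}\rho^3).
\end{equation}

Fix $\kappa$ as in Theorem~\ref{thm:pair}. Let $n_j$ be the least integer $n_j\geq\kappa/(\tau_j\rho^2)$ for which $n_j\omega_j$ is within $|\omega_j|$ of $2\kappa$ modulo $2\pi$. It exceeds the lower bound by $O(\Theta^3)$. Therefore
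\[
e^{in_j\omega_j}\to e^{2i\kappa},\qquad n_j\tau_j\rho^2\to\kappa,\qquad n_j\Theta^{N_1}\rho^3=O(\Theta^{-1}).
\]
In coordinates that rotate by $\omega_j$ at each step, the main term of \eqref{rescaled} is $\id+O(1/n_j)$ in $C^5$, and the error is $o(1/n_j)$ in $C^4$. By the discrete Gronwall inequality, the $n_j$-th iterate of \eqref{rescaled} converges to $\mathcal T$ in $C^4(\D_3)$.

By (1), $|p_1-p_2|=o(\rho)$. So both maps $z\mapsto\rho^{-1}(\beta_j(\rho z)-p_1)$ converge to the identity with all derivatives. It follows that the two area-preserving maps
\[
z\mapsto\rho^{-1}\big(S_j^{n_j}(p_1+\rho z)-p_1\big),\qquad j=1,2,
\]
converge to $\mathcal T$ in $C^4(\D_2)$ as $\Theta\to\infty$.

The origin is the only fixed point of $\mathcal T$ in $\D_2$, and it is nondegenerate. So for large $\Theta$ each of these maps has exactly one fixed point. These points are $0$ and $(p_2-p_1)/\rho\neq0$. By Theorem~\ref{thm:pair}, there is $\Theta_0$ such that $(S_1,S_2)$ is a universal pair for every $\Theta\geq\Theta_0$. Lemma~\ref{lem:key} completes the proof.
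\end{proof}

\appendix

\section{The passage near parabolic infinity}\label{app:passage}

Here we prove Proposition~\ref{prop:passage}. Passages near parabolic infinity are studied at the $C^1$ level in \cite{Mo,GMPS}, and at the $C^2$ level for restricted problems in \cite{GMP}. We need all derivatives, and obtain them by letting the data be complex. The two real components of $z$ are complexified separately. Constants may depend on the masses, $H_0$ and $\Theta$.

\begin{proof}[Proof of Proposition~\ref{prop:passage}]
We treat the outgoing leg $s>0$. The incoming leg is the same, with $-s$ and $v$ in place of $s$ and $u$, by \eqref{phases}.

\medskip
\noindent\textbf{Step 1: The equations.}
Let $X(s;E,G)$ be the Kepler motion with pericenter on the positive real axis at $s=0$. In Levi-Civita form, with $e=\sqrt{1+2EG^2}$, we have $X=\zeta(\xi)^2$ and $s=\int_0^\xi|\zeta|^2$, where
\[
\zeta''=\tfrac12E\zeta,\qquad \zeta(0)=G/\sqrt{1+e},\qquad \zeta'(0)=\tfrac i2\sqrt{1+e}.
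\]
Let $I_*=[-\pi^{2/3}/2,0]$, and note that $T(E)\geq2$ for negative $E\in I_*$. The formulas show that $X(1;E,G)$ is analytic and nonzero near $I_*\times\{0\}$. By scaling,
\[
X(s;E,G)=s^{2/3}X(1;s^{2/3}E,s^{-1/3}G).
\]
The two properties of $R$ stated after \eqref{ham} now give
\[
R=s^{-2}\tilde R(s^{-1/3},s^{2/3}E,\lambda,L,z),
\]
where $\tilde R$ is holomorphic and bounded in a complex neighborhood of $\{0\}\times I_*\times\T\times\{L_0\}\times\overline{\mathcal D}$.

Solve $H=H_0$ for $L$, and use $s$ as the independent variable. We have $\dot s=1+R_E$, $\dot E=-R_s$ and $\dot\lambda=\nu L^{-3}+R_L$. So for large $|s|$, in a smaller neighborhood,
\begin{equation}\label{ode}
\frac{dE}{ds}=O(|s|^{-3}),\qquad \frac{d\lambda}{ds}=\varpi(E)+O(|s|^{-4/3}),\qquad \frac{dz}{ds}=O(|s|^{-2}).
\end{equation}
The error terms are holomorphic. Their derivatives in $\lambda$ and $z$ obey the same bounds, and a derivative in $E$ costs a factor $|s|^{2/3}$.

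\medskip
\noindent\textbf{Step 2: A contraction map.}
Let $(u,v,z_1)$ be complex and within a small fixed distance $c$ of a compact subset of $\R^2\times\overline{\mathcal D}$. Let $E_1$ be given by \eqref{chart}, and put $s_1=T(E_1)/2$. We solve \eqref{ode} on the straight segment from $s_1$ to $s_0$, in the form
\[
E=E_1+x_1(s),\qquad \lambda=u+\varpi(E_1)s+x_2(s),\qquad z=z_1+x_3(s),
\]
with $x(s_1)=0$.

For large $n$ the segment is almost parallel to the real axis, and $s^{2/3}E_1=-\frac12\pi^{2/3}(s/s_1)^{2/3}$ is close to $I_*$. The imaginary part of $u+\varpi(E_1)s$ is affine along the segment. By \eqref{chart} and \eqref{phases}, it is at most $c+o(1)$ in modulus at both ends. So for small $c$ the bounds \eqref{ode} apply whenever
\[
\|x\|:=\sup\big(|s|^{3/2}|x_1|+|x_2|+|x_3|\big)\leq c.
\]

Consider the operator that integrates the equations for $x$ from $s_1$ to $s$. By \eqref{ode}, it sends this ball to functions satisfying
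\begin{equation}\label{decay}
|x_1(s)|\leq C|s|^{-2},\qquad |x_2(s)|+|x_3(s)|\leq C|s|^{-1/3}.
\end{equation}
The difference of the images of $x$ and $\tilde x$ satisfies the same bounds multiplied by $\|x-\tilde x\|$. Thus for large $s_0$, independent of the compact set, the operator is a contraction of the ball, with constant $O(s_0^{-1/3})$. The value of the solution at $s_0$ is $\Omega_n^+(u,v,z_1)$. It is holomorphic in the data and bounded uniformly in $n$.

The same argument with $E_1=0$ and $s_1=\infty$ defines $\Omega^+(u,z_1)$. By \eqref{decay} and Cauchy's estimates, its $(\lambda,z)$ component is $C^1$ close to $(u+\varpi(0)s_0,z_1)$. So $\Omega^+$ is an embedding.

\medskip
\noindent\textbf{Step 3: The limit.}
For real data, any limit point of $\Omega_n^+(u,v,z_1)$ generates a solution on $[s_0,\infty)$ that satisfies \eqref{decay} with $E_1=0$. By uniqueness of the fixed point, the limit is $\Omega^+(u,z_1)$. Vitali's theorem gives convergence with all derivatives. Likewise $L\circ\chi_n\to L_0$ with all derivatives, since $E_1$ and $R$ tend to zero uniformly for complex data. Along both legs
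\[
\ddot r=-r^{-2}+O(r^{-3})<0,
\]
so $\dot r$ vanishes there only once.

The orbit of $\Omega^+(u,z_1)$ lies in $W^+$ and has $z^+=z_1$. Conversely, along an orbit of $W^+$ the formula for $\ddot r$ gives $\dot r>0$ and $\dot r^2\sim2/r$ for large $t$. Hence $\dot E=O(r^{-4}\dot r)$. Since $E\to0$, we get $E=O(r^{-3})=O(s^{-2})$. So \eqref{ode} applies, and $\lambda-\varpi(0)s$ has a limit $u$. By uniqueness of the fixed point on a half-line, the orbit is that of $\Omega^+(u,z^+)$.
\end{proof}

\section{An invariant graph}\label{app:graph}

The following is a version of the center manifold theorem for maps in cross form. We include the short proof.

\begin{lemma}\label{lem:graph}
Let $k\geq1$. Let $\hat S$ be a smooth compactly supported diffeomorphism of $\R^2$, and let $a,b\in C_c^\infty(\R^2)$. There is $M>0$ with the following property. Suppose that $f_i(u,v',\zeta)$, $i=1,2,3$, have $C^{k+1}$ norm at most $t$ on $[-M,M]^2\times\R^2$, where $t$ is small. Then there are functions $U,V$ of $C^k$ norm at most $M$, and a diffeomorphism $\Psi$ with $\|\Psi-\hat S\|_{C^k}=O(t)$, such that
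\begin{equation}\label{graph}
V=a+f_1,\qquad U\circ\Psi=b+f_2,\qquad \Psi=\hat S+f_3,
\end{equation}
where the $f_i$ are evaluated at $(U(\zeta),V(\Psi(\zeta)),\zeta)$.
\end{lemma}

\begin{proof}
Let $M$ exceed the $C^{k,1}$ norms of $a$ and $b\circ\hat S^{-1}$ by at least $1$. Let $\mathcal X$ be the set of pairs $(U,V)$ of functions with $C^{k,1}$ norm at most $M$. It is complete in the supremum metric.

For $(U,V)\in\mathcal X$ and each $\zeta$, the third equation in \eqref{graph} is a contraction in the unknown $\Psi(\zeta)$. Differentiating it shows that its solution satisfies $\|\Psi-\hat S\|_{C^{k,1}}=O(t)$, uniformly on $\mathcal X$. In particular $\Psi$ is a diffeomorphism. Define
\[
\tilde U=(b+f_2)\circ\Psi^{-1},\qquad \tilde V=a+f_1.
\]
This pair is within $O(t)$ of $(b\circ\hat S^{-1},a)$ in $C^{k,1}$, so it belongs to $\mathcal X$.

If $(U,V)$ changes by $\delta$ in the supremum norm, then $\Psi$, $\Psi^{-1}$, $\tilde U$ and $\tilde V$ change by $O(t\delta)$. So $(U,V)\mapsto(\tilde U,\tilde V)$ is a contraction for small $t$, and its fixed point satisfies \eqref{graph}.
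\end{proof}

\end{document}
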